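# Predicting last exits in any dimension: universal thresholds and a Wiener–Hopf inequality for arbitrary sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stopping as close as possible to the last visit of a Lévy process in $\mathbb R^d$ to an arbitrary Borel set. Under $L^1$ loss, one should always continue while the return probability exceeds $1/2$, and always stop once it has fallen to $0.1866\ldots$. Both constants are sharp. For Brownian motion we find the sharp constant in each dimension, solve the problem for all ellipsoids, and prove that the ball is the most predictable target. The proofs rest on two inequalities for random walks that replace the Wiener–Hopf factorisation when the set is not a half-line. One of them also proves the sharp Friedland–Hayman inequality for the fractional Laplacian, left open by Terracini, Verzini and Zilio.

## 1. Introduction

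### 1.1 The problem and previous results

Let $X$ be a Lévy process in $\mathbb R^d$ with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions. For a Borel set $K$ put
$$\gamma=\sup\{t>0:X_t\in K\},\qquad h(x)=P_x(\gamma>0),\qquad \sigma_a=\inf\{t\ge0:h(X_t)\le a\},$$
with $\sup\emptyset=0$. The return probability $h$ is excessive, and $h(X_t)=P(\gamma>t\mid\mathcal F_t)$ has càdlàg paths [BG].

Fix $p\in(0,1)$. The loss of a stopping time $\tau$ is
$$p(\tau-\gamma)^++(1-p)(\gamma-\tau)^+=(1-p)\gamma-\int_0^\tau(1_{\{\gamma>t\}}-p)\,dt .$$
Minimising its mean amounts to maximising
$$J(\tau)=E\int_0^\tau\big(h(X_t)-p\big)\,dt$$
over integrable stopping times. As in [GH], we take this as the problem even when $E\gamma=\infty$. For $p=1/2$ we have $E|\tau-\gamma|=E\gamma-2J(\tau)$. The *continuation set* $\mathcal C$ consists of the starting points for which $\sup_\tau J(\tau)>0$.

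Du Toit, Peskir and Shiryaev [DPS] predicted the last zero of Brownian motion with drift on a finite horizon. Glover and Hulley [GH] solved the $L^1$ problem for transient one-dimensional diffusions. Baurdoux and Pedraza treated a spectrally negative Lévy process and a half-line, with $L^1$ loss [BP1], with an exponential horizon [BP2], and with higher power losses [BP3]. Baurdoux and van Schaik [BS] predicted the time of the supremum of a real Lévy process.

These works all use the order of the real line. To my knowledge, no comparable result was available for general targets or for non-radial problems in higher dimensions.

### 1.2 New results on prediction

For $d\ge3$ put $q=d/(d-2)$. Define increasing concave bijections of $[0,1]$ by
$$\psi_\infty(t)=t+t\log\frac1t,\qquad \psi_d(t)=\frac{qt-t^q}{q-1}.$$
They satisfy $t\le\psi_d(t)\le\psi_\infty(t)$, $\psi_d\to\psi_\infty$ as $d\to\infty$, and
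$$\psi_\infty(t)-t\psi_\infty'(t)=t,\qquad \psi_d(t)-\frac tq\psi_d'(t)=t. \tag{1}$$

**Theorem 1 (universal thresholds).** *Let $X$ be any Lévy process and $\psi=\psi_\infty$, or let $X$ be standard Brownian motion in $\mathbb R^d$, $d\ge3$, and $\psi=\psi_d$. Put $\theta=\psi^{-1}(p)$. Then for every Borel set $K$,*
$$\{h>p\}\subset\mathcal C\subset\{h>\theta\}.$$
*Moreover, $J(\tau\wedge\sigma_\theta)\ge J(\tau)$ for every integrable $\tau$, and $J(\tau\vee\sigma_p)\ge J(\tau)$ if $E\sigma_p<\infty$. Neither threshold can be improved, either for the class of all Lévy processes or for Brownian motion in a fixed dimension.*

The substance is the second inclusion. Take $p=1/2$.

- For $\psi_\infty$, the number $x=1/\theta$ solves $x-2\log x-2=0$, so $\theta=0.1866\ldots$. This is the equation in [GH] for geometric Brownian motion.
- For $\psi_d$, we have $\theta=\rho^{2-d}$ with $\rho^d-d\rho^2+d=2$. This is the equation in [GH] for the Bessel process. In $\mathbb R^3$, $\theta=0.3472\ldots$.

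Thus two worked examples of [GH] give the extreme cases over all targets. No such bound holds for general diffusions, since the threshold in [GH] can be made arbitrarily small by changing the speed measure. Theorem 1 includes finite horizons and moving targets, because $(t,X_t)$ is a Lévy process.

For a general target we do not obtain a formula for the optimal boundary. However, a single explicit rule is always nearly optimal.

**Theorem 2 (one rule for all problems).** *Let $a=0.3178\ldots$ solve $\psi_\infty(a)=1-a$, and let $C_*=(1-a)/a=2.146\ldots$. For every Lévy process and Borel set with $E\gamma<\infty$,*
$$E|\sigma_a-\gamma|\le C_*\inf_\tau E|\tau-\gamma|.$$
*No rule $\sigma_b$ with a fixed $b\in(0,1)$ achieves a smaller universal constant.*

For ellipsoids there is an exact solution. Given $\alpha_1,\dots,\alpha_d>0$ and $s\ge0$, put
$$\mathcal E_s=\Big\{x:\sum_i\frac{x_i^2}{\alpha_i^2+s}<1\Big\},\qquad v(s)=\prod_i(\alpha_i^2+s)^{1/2},\qquad H(s)=\frac{\int_s^\infty dr/v(r)}{\int_0^\infty dr/v(r)}.$$

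**Theorem 3 (ellipsoids).** *Let $X$ be Brownian motion in $\mathbb R^d$, $d\ge3$, and $K=\overline{\mathcal E_0}$. It is optimal to stop on leaving the confocal ellipsoid $\mathcal E_{s_*}$, where $s_*$ is the unique root of $H(s)-sH'(s)=p$.*

Next, start Brownian motion from the normalised equilibrium measure of $K$. This is the law of the first hit of $K$ by a path arriving from infinity. The mean of $\gamma$ is then finite exactly when $d\ge5$.

**Theorem 4 (the ball is the most predictable target).** *Let $d\ge5$, let $K$ be compact and non-polar, and start Brownian motion as above. Put $\theta=\psi_d^{-1}(1/2)$. Every stopping time satisfies*
$$E|\tau-\gamma|\ge c_d\,E\gamma,\qquad c_d=1-(2-q)\int_\theta^1\big(\psi_d(t)-\tfrac12\big)t^{-q}\,dt.$$
*Equality holds for a ball with $\tau=\sigma_\theta$. Conversely, equality forces $K$, with its holes filled, to be a ball up to a null set.*

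Numerically, $c_5\approx0.83$ and $\lim_d c_d\approx0.526$.

### 1.3 Three further inequalities

**Theorem 5 (decoupling).** *Let $X$ be a Lévy process started at a point. Let $f\ge0$ be universally measurable, with $t\mapsto f(X_t)$ a.s. right-continuous. For every integrable stopping time $\tau$,*
$$E\int_0^\tau f(X_t)\,dt\le E\tau\cdot E\sup_{t\ge0}f(X_t).$$

So the undiscounted Gittins index is at most the expected maximal reward. For monotone rewards on the line, the index is known to have a Wiener–Hopf representation [KM]. Theorem 5 needs neither monotonicity nor dimension one.

**Theorem 6 (a sharp two-phase boundary inequality).** *Let $\Omega\subset\mathbb R^d$, $d\ge3$, be a bounded open set with smooth boundary. Let $T(x)$ be the mean Brownian exit time from $\Omega$, and $k(x)$ the probability of hitting $\overline\Omega$. At every point of $\partial\Omega$,*
$$|\nabla T|\,|\nabla k|\le\frac{2(d-2)}d,$$
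*where the gradients are taken from inside and outside respectively. Equality holds for balls.*

For the last result let $d\ge2$ and $0<s<1$. Let $\mathbb S^d_+$ be the upper unit hemisphere in $\{(x,y)\in\mathbb R^d\times\mathbb R\}$. For an open subset $\omega$ of its equator $\mathbb S^{d-1}$, put
$$\lambda(\omega)=\inf\left\{\frac{\int_{\mathbb S^d_+}y^{1-2s}|\nabla\varphi|^2}{\int_{\mathbb S^d_+}y^{1-2s}\varphi^2}:\ \varphi=0\text{ on }\mathbb S^{d-1}\setminus\omega\right\}.$$
Define $\beta(\omega)\ge0$ by $\beta(\beta+d-2s)=\lambda(\omega)$.

Terracini, Verzini and Zilio [TVZ1, TVZ2] proved a fractional Alt–Caffarelli–Friedman monotonicity formula with exponent
$$\nu^{\rm ACF}=\inf\big\{\tfrac12(\beta(\omega_1)+\beta(\omega_2)):\omega_1\cap\omega_2=\emptyset\big\}.$$
They showed that $\beta(\emptyset)=2s$ and $0<\nu^{\rm ACF}\le s$, and left the value open. Its limit as $s\to1$ was studied in [TTV]. The classical case is the theorem of Friedland and Hayman [FH].

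**Theorem 7 (fractional Friedland–Hayman inequality).** *If $\omega_1\cap\omega_2=\emptyset$, then $\beta(\omega_1)+\beta(\omega_2)\ge2s$. Hence $\nu^{\rm ACF}=s$ for all $d\ge2$ and $0<s<1$.*

## 2. Two lemmas on random walks

Let $S$ be any random walk in $\mathbb R^d$ with $S_0=0$, and write $Pf(x)=Ef(x+S_1)$.

For two complementary half-lines, the first lemma is an equality. It is Sparre Andersen's decomposition at the minimum [F, Ch. XII]. We observe that half of that argument uses no order structure.

**Lemma 8.** *For each $j\ge1$ let $A_j^+,A_j^-$ be disjoint Borel sets. Put $a_k^\pm=P(S_j\in A_j^\pm\text{ for }1\le j\le k)$, with $a_0^\pm=1$. Then for every $n\ge0$,*
$$\sum_{k=0}^n a_k^-a_{n-k}^+\le1.$$

*Proof.* For $0\le k\le n$ consider the event
$$G_k=\{S_k-S_i\in A^-_{k-i}\text{ for }0\le i<k\}\cap\{S_j-S_k\in A^+_{j-k}\text{ for }k<j\le n\}.$$
By independence and reversal of the first $k$ increments, $P(G_k)=a_k^-a_{n-k}^+$. If $k<l$, then $G_k$ requires $S_l-S_k\in A^+_{l-k}$, while $G_l$ requires $S_l-S_k\in A^-_{l-k}$. So the events are disjoint. ∎

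The second lemma uses a running-minimum functional of the kind familiar from Gittins index theory [EK].

**Lemma 9.** *Let $g:\mathbb R^d\to[0,1]$ be universally measurable with $Pg\le g$. Let $\Pi:[0,1]\to[0,\infty)$ be nondecreasing, and let $L\ge0$ be a bounded Borel function with*
$$\Pi(u)-\Pi(t)\le L(t)(u-t)\qquad(0\le t\le u\le1).$$
*Put $F=\Pi(g)-gL(g)$. Let $Y$ be a random walk with kernel $P$ relative to some filtration. Let $\nu$ be a bounded stopping time such that $\Pi(g(Y_0))=0$ on $\{\nu>0\}$. Then*
$$E\sum_{n<\nu}F(Y_n)\le0.$$

*Proof.* Fix $x$ and put
$$I_n=\min_{1\le k\le n}g(x+S_k),\qquad m_n=E\min_{0\le k\le n}g(x+S_k).$$
Write $S_k=S_1+S'_{k-1}$, where $S'$ is a copy of $S$ independent of $S_1$. Integrating first over $S_1$ gives
$$EI_n\le E\min_{0\le j<n}Pg(x+S'_j)\le m_{n-1}.$$
Since $E(I_n-g(x))^+=EI_n-m_n$, summing over $n$ yields
$$\sum_{n\ge1}E\big(I_n-g(x)\big)^+\le m_0=g(x). \tag{2}$$

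Define
$$U(x)=\sum_{n\ge0}E\,\Pi\Big(\min_{0\le k\le n}g(x+S_k)\Big)\in[0,\infty].$$
Then $PU(x)=\sum_{n\ge1}E\,\Pi(I_n)$. By hypothesis,
$$\Pi(I_n)\le\Pi(g(x)\wedge I_n)+L(g(x))\,(I_n-g(x))^+.$$
Together with (2), this gives $PU+F\le U$.

The function $U$ vanishes wherever $\Pi(g)$ does. Hence
$$1_{\{\nu>0\}}\Big(U(Y_n)+\sum_{j<n}F(Y_j)\Big)$$
is a supermartingale starting at $0$. Its integrability follows by induction, since $F$ is bounded. Stop it at $\nu$ and use $U\ge0$. ∎

## 3. General Lévy processes

**Proof of Theorem 5.** Let $X_0=x$, fix $\delta>0$, and put $Y_n=X_{n\delta}$. For $\ell>0$ let
$$g(z)=P_z\big(f(Y_n)>\ell\text{ for some }n\ge0\big).$$
Then $Pg\le g$, and $g=1$ on $\{f>\ell\}$. Apply Lemma 9 with $\Pi(t)=(t-g(x))^+$ and $L(t)=1_{\{t<1\}}$. Here $F\ge1_{\{f>\ell\}}-g(x)$, so
$$E\sum_{n<\nu}1_{\{f(Y_n)>\ell\}}\le E\nu\cdot P\big(\sup_nf(Y_n)>\ell\big).$$
By monotone convergence this holds for $\nu=\lceil\tau/\delta\rceil$. Integrating over $\ell$ gives
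$$E\Big[\delta\sum_{n\delta<\tau}f(X_{n\delta})\Big]\le(E\tau+\delta)\,E\sup_tf(X_t).$$
Let $\delta\to0$, using right-continuity and Fatou's lemma. ∎

**Proposition 10.** *Let $X$ be a Lévy process and $\theta\in(0,1)$. Let $\sigma\le\tau$ be integrable stopping times with $h(X_\sigma)\le\theta$ on $\{\sigma<\tau\}$. Then*
$$E\int_\sigma^\tau\big(h(X_t)-\psi_\infty(\theta)\big)\,dt\le0.$$

*Proof.* By truncation we may assume $\tau$ is bounded. Apply Lemma 9 with
$$g=h,\qquad Y_n=X_{\sigma+n\delta},\qquad\nu=\lceil(\tau-\sigma)/\delta\rceil,$$
$$\Pi=(\psi_\infty-\psi_\infty(\theta))^+,\qquad L(t)=\psi_\infty'(t\vee\theta).$$
Concavity of $\psi_\infty$ gives the hypothesis on $L$.

Where $h\ge\theta$, (1) gives $F=h-\psi_\infty(\theta)$. Where $h<\theta$, we have $F=-h\log(1/\theta)\ge h-\psi_\infty(\theta)$. Thus
$$E\sum_{n<\nu}\big(h(Y_n)-\psi_\infty(\theta)\big)\le0.$$
Multiply by $\delta$ and let $\delta\to0$. The Riemann sums converge boundedly, because $h(X_t)$ is càdlàg. ∎

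## 4. Proof of Theorem 6

We invert space at the boundary point, invert time, and apply Lemma 8.

**Step 1: inversion in space.** Take the boundary point to be $0$, with inner normal $e_1$. Put $\kappa_+=|\nabla T(0)|$ and $\kappa_-=|\nabla k(0)|$. Let $\Omega_+=\Omega$ and $\Omega_-=\mathbb R^d\setminus\overline\Omega$.

Let $D_\pm$ be the images of $\Omega_\pm$ under $x\mapsto x/|x|^2$, with the origin added to $D_-$. These are disjoint open sets. The interior and exterior tangent balls at $0$ show that $\{\pm y_1>c\}\subset D_\pm$ for some $c$. Hence $\partial D_\pm\subset\{|y_1|\le c\}$.

Let $B$ be Brownian motion and $\zeta_\pm$ its a.s. finite exit time from $D_\pm$. Define
$$M_\pm(y)=\pm\big(y_1-E_yB^1_{\zeta_\pm}\big).$$
This function is harmonic in $D_\pm$, equals $\pm y_1+O(1)$ there, is continuous, and vanishes off $D_\pm$. Optional stopping at $t\wedge\zeta_\pm$, together with $\pm B^1_t\ge-c$ for $t<\zeta_\pm$, gives
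$$M_\pm(y)=\lim_{t\to\infty}E_y\big[(\pm B_t^1)^+;\ \zeta_\pm>t\big]\ge0. \tag{3}$$
We claim that
$$\kappa_+=\frac2d\int_0^\infty E_0M_+(B_{1/s})\,ds,\qquad\kappa_-=2(d-2)M_-(0). \tag{4}$$

The Kelvin transforms $N_\pm(x)=|x|^{2-d}M_\pm(x/|x|^2)$ are harmonic in $\Omega_\pm$. They are smooth up to $\partial\Omega\setminus\{0\}$ and vanish there. Near $0$ they equal $\pm x_1|x|^{-d}+O(|x|^{2-d})$.

Put $w_+=T$ and $w_-=1-k$. These functions are smooth up to $\partial\Omega$, vanish on it, and satisfy $\nabla w_\pm(0)=\pm\kappa_\pm e_1$. Let $\eta$ be smooth and radial, equal to $0$ near $0$ and to $1$ outside the unit ball. Put $\eta_\varepsilon(x)=\eta(x/\varepsilon)$, and write $|\mathbb S|$ for the area of $\mathbb S^{d-1}$. Rescaling gives
$$\begin{aligned}\lim_{\varepsilon\to0}\int_{\Omega_\pm}N_\pm\big(2\nabla\eta_\varepsilon\cdot\nabla w_\pm+w_\pm\Delta\eta_\varepsilon\big)&=\kappa_\pm\int_{x_1>0}\frac{x_1}{|x|^d}\big(2\partial_1\eta+x_1\Delta\eta\big)\,dx\\&=\kappa_\pm\frac{|\mathbb S|}{2d}\int_0^\infty\big((d+1)\eta'+r\eta''\big)\,dr=\frac{\kappa_\pm|\mathbb S|}2.\end{aligned}$$

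Now apply Green's identity to $N_\pm$ and $\eta_\varepsilon w_\pm$. In $\Omega_-$, the function $w_-$ is harmonic and tends to $1$ at infinity, where $N_-=M_-(0)|x|^{2-d}+O(|x|^{1-d})$. The boundary term on a large sphere therefore tends to $(d-2)|\mathbb S|M_-(0)$. This proves the formula for $\kappa_-$.

In $\Omega_+$ there is no boundary term and $\Delta T=-2$. So
$$\frac{\kappa_+|\mathbb S|}2=2\int_\Omega N_+=2\int M_+(y)|y|^{-d-2}\,dy.$$
The formula for $\kappa_+$ follows from
$$\int_0^\infty\Big(\frac s{2\pi}\Big)^{d/2}e^{-s|y|^2/2}\,ds=\frac{2d}{|\mathbb S|}\,|y|^{-d-2}.$$

By (4), it remains to prove
$$2M_-(0)\int_0^\infty E_0M_+(B_{1/s})\,ds\le1. \tag{5}$$

**Step 2: applying Lemma 8.** We use two classical facts about the standard Gaussian walk on $\mathbb R$. Its first $N$ partial sums are all positive with probability $\binom{2N}N4^{-N}\sim(\pi N)^{-1/2}$ [F]. Conditionally on this event, its endpoint divided by $\sqrt N$ converges in law to the density $xe^{-x^2/2}$, $x>0$ [I].

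Let $W$ be Brownian motion from $0$. Fix $0<\delta<R$, and put $\varepsilon=\delta/N$. Apply Lemma 8 to $S_j=W_{j\varepsilon}$, with
$$A_j^\pm=\{\pm x_1>0\}\quad(j\le N),\qquad A_j^\pm=j\varepsilon D_\pm\quad(j>N).$$
Since $a_k^-$ is nonincreasing in $k$, the lemma with $n=\lfloor R/\varepsilon\rfloor$ gives
$$\varepsilon^{-1/2}a^-_{\lfloor R/\varepsilon\rfloor}\int_\delta^R\varepsilon^{-1/2}a^+_{\lfloor s/\varepsilon\rfloor}\,ds\le1. \tag{6}$$

For $s>\delta$ put
$$\phi^\pm_s(w)=P\big(w+W_{r-\delta}\in rD_\pm\text{ for all }r\in[\delta,s]\big).$$
This function is lower semicontinuous, because $D_\pm$ is open and $[\delta,s]$ is compact. Let $G_N^\pm$ be the event that $\pm S^1_j>0$ for $1\le j\le N$. The Markov property gives
$$a^\pm_{\lfloor s/\varepsilon\rfloor}\ge P(G_N^\pm)\,E\big[\phi_s^\pm(W_\delta)\mid G_N^\pm\big].$$

As $N\to\infty$, we have $\varepsilon^{-1/2}P(G_N^\pm)\to(\pi\delta)^{-1/2}$. The conditional law of $W_\delta$ converges to its unconditional law weighted by $\sqrt{2\pi/\delta}\,(\pm w_1)^+$. By the portmanteau theorem,
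$$\liminf_{N\to\infty}\varepsilon^{-1/2}a^\pm_{\lfloor s/\varepsilon\rfloor}\ge\sqrt2\,f_\delta^\pm(s),$$
where
$$f_\delta^\pm(s)=E\big[(\pm W^1_\delta/\delta)^+;\ W_r/r\in D_\pm\text{ for all }r\in[\delta,s]\big].$$
Fatou's lemma in (6) yields
$$2f_\delta^-(R)\int_\delta^Rf_\delta^+(s)\,ds\le1. \tag{7}$$

**Step 3: inversion in time.** The process $B_t=tW_{1/t}$ is Brownian motion from $0$, and
$$f_\delta^\pm(s)=E\big[(\pm B^1_{1/\delta})^+;\ B_t\in D_\pm\text{ for all }t\in[1/s,1/\delta]\big].$$
The Markov property at time $1/s$, (3) and Fatou's lemma give
$$\liminf_{\delta\to0}f_\delta^\pm(s)\ge E_0M_\pm(B_{1/s}).$$
Hence (7) implies
$$2E_0M_-(B_{1/R})\int_0^RE_0M_+(B_{1/s})\,ds\le1.$$
Letting $R\to\infty$ proves (5).

For a ball of radius $\rho$, $\kappa_+=2\rho/d$ and $\kappa_-=(d-2)/\rho$, so equality holds. ∎

## 5. The sharp bound for Brownian motion

Let $X$ be Brownian motion in $\mathbb R^d$, $d\ge3$. Suppose $U$ is continuous with compact support, $f$ is bounded Borel, and $-\frac12\Delta U\ge f$ in distributions. Mollification and Itô's formula give, for integrable stopping times $\sigma\le\tau$,
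$$E\int_\sigma^\tau f(X_t)\,dt\le EU(X_\sigma)-EU(X_\tau), \tag{8}$$
with equality if $-\frac12\Delta U=f$.

**Proposition 11.** *Let $g:\mathbb R^d\to[0,1]$ be superharmonic and $\theta\in(0,1)$. Let $T_t(x)$ be the mean exit time from $\{g>t\}$, which is zero off that set. Put*
$$U=\int_\theta^1\psi_d'(t)\,T_t\,dt,\qquad\mu(t)=|\{g>t\}|.$$

*(a) For integrable stopping times $\sigma\le\tau$,*
$$E\int_\sigma^\tau\big(g(X_t)-\psi_d(\theta)\big)\,dt\le E\big[U(X_\sigma);\ \sigma<\tau\big].$$

*(b) The function $t^q\mu(t)$ is nonincreasing on $(0,1)$.*

*Proof.* Radial mollifications of $g\wedge n|x|^{2-d}$ at scale $1/n$ are smooth and superharmonic, vanish at infinity, and increase to $g$. Their level sets increase to those of $g$, so their mean exit times are at most $T_t$. It therefore suffices to treat smooth $g$ vanishing at infinity.

By Sard's theorem, almost every $t\in(0,1)$ is a regular value. Then $\Omega_t=\{g>t\}$ is bounded with smooth boundary. The probability $k$ of hitting $\overline{\Omega_t}$ satisfies $k\le g/t$, with equality on $\partial\Omega_t$. So $|\nabla k|\ge|\nabla g|/t$ there, and Theorem 6 gives
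$$\tfrac12|\nabla T_t|\le\frac t{q|\nabla g|}\qquad\text{on }\partial\Omega_t.$$
Writing $dS_t$ for surface measure on $\partial\Omega_t$, we obtain
$$-\tfrac12\Delta T_t=1_{\Omega_t}-\tfrac12|\nabla T_t|\,dS_t\ \ge\ 1_{\Omega_t}-\frac tq\,\frac{dS_t}{|\nabla g|}. \tag{9}$$

Integrate (9) against $\psi_d'(t)\,dt$ over $(\theta,1)$. The coarea formula and (1) give
$$-\tfrac12\Delta U\ge\Big(\psi_d(g)-\psi_d(\theta)-\frac gq\psi_d'(g)\Big)1_{\{g>\theta\}}=\big(g-\psi_d(\theta)\big)1_{\{g>\theta\}}\ge g-\psi_d(\theta).$$
On the critical set of $g$ the coarea term is absent, which only strengthens the first inequality. The function $U$ is nonnegative, continuous and compactly supported. So (8) proves (a).

Integrating (9) over $\mathbb R^d$ gives, for almost every $t$,
$$\mu(t)\le\frac tq\int\frac{dS_t}{|\nabla g|}\le-\frac tq\mu'(t).$$
Since $\mu$ is nonincreasing, the singular part of its derivative is nonpositive. This proves (b). ∎

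## 6. Proofs of the prediction theorems

### Proof of Theorem 3

For $x\notin K$ define $s(x)>0$ by $x\in\partial\mathcal E_{s(x)}$. The classical formula for the capacitary potential of an ellipsoid [K] says that $h=H(s(x))$ off $K$. On $K$ we have $h=1$.

Put $\Gamma(s)=H(s)-sH'(s)$. Since $vH'$ is a negative constant, $H''=-H'v'/v>0$. Therefore $\Gamma$ decreases strictly from $1$ to $0$, so $s_*$ is well defined, and
$$\Gamma+\Gamma'v/v'=H. \tag{10}$$

The mean exit time from $\mathcal E_s$ is
$$\widetilde T_s(x)=\frac{v(s)}{2v'(s)}\Big(1-\sum_i\frac{x_i^2}{\alpha_i^2+s}\Big)^+.$$
On $\partial\mathcal E_s$ put $n_i=x_i/(\alpha_i^2+s)$. There $|\nabla s(x)|=2/|n|$ and $|\nabla\widetilde T_s|=|n|\,v/v'$. Hence
$$-\tfrac12\Delta\widetilde T_s=1_{\mathcal E_s}-\frac{v(s)}{v'(s)}\,\frac{dS}{|\nabla s(x)|}.$$

Define $\widetilde U=\int_0^{s_*}(-\Gamma'(s))\,\widetilde T_s\,ds$. The coarea formula and (10) give
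$$-\tfrac12\Delta\widetilde U=(h-p)1_{\mathcal E_{s_*}}\ge h-p,$$
since $h\le H(s_*)<p$ outside $\mathcal E_{s_*}$. The function $\widetilde U$ is positive in $\mathcal E_{s_*}$ and zero elsewhere. By (8), $J(\tau)\le E\widetilde U(X_0)$ for every integrable $\tau$, with equality at the exit time from $\mathcal E_{s_*}$. In particular $\mathcal C=\{h>H(s_*)\}$. ∎

### Proof of Theorem 1

The integrand $h(X_t)-p$ is positive before $\sigma_p$. This gives $J(\tau\vee\sigma_p)\ge J(\tau)$. If $h(x)>p$, then $\sigma_p>0$ almost surely, so $J(\sigma_p\wedge1)>0$ and $x\in\mathcal C$.

Put $\sigma=\tau\wedge\sigma_\theta$. By right-continuity, $h(X_\sigma)\le\theta$ on $\{\sigma<\tau\}$. For a general Lévy process apply Proposition 10. For Brownian motion apply Proposition 11(a) to the superharmonic function $h$, noting that $U=0$ on $\{h\le\theta\}$. In both cases $J(\tau)\le J(\sigma)$. If $h(x)\le\theta$, then $\sigma=0$, so $x\notin\mathcal C$.

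Sharpness follows from Theorem 3. For the unit ball, $H(s)=(1+s)^{1-d/2}$ and $\Gamma=\psi_d\circ H$. So $\mathcal C=\{h>\psi_d^{-1}(p)\}$. As $d\to\infty$ this threshold tends to $\psi_\infty^{-1}(p)$.

For the other threshold take $\alpha_1=\alpha_2=\varepsilon$ and all other $\alpha_i=1$. Then $v(s)\ge s$, so
$$0<p-H(s_*)=-s_*H'(s_*)\le\Big(\int_0^\infty\frac{dr}{v(r)}\Big)^{-1}\longrightarrow0\qquad(\varepsilon\to0).\qquad∎$$

### Proof of Theorem 2

We may assume $E\tau<\infty$. Also $aE\sigma_a\le E\int_0^\infty h(X_t)\,dt=E\gamma<\infty$. We have
$$E|\tau-\gamma|=E\Big[\int_0^\tau(1-h(X_t))\,dt+\int_\tau^\infty h(X_t)\,dt\Big],$$
and the same formula holds for $\sigma_a$. The two integrands differ only between $\tau$ and $\sigma_a$.

For $\tau\le t<\sigma_a$ we have $h(X_t)>a$, and so $1-h(X_t)\le C_*h(X_t)$. For the other interval, Proposition 10 and $\psi_\infty(a)=1-a$ give
$$E\int_{\sigma_a\wedge\tau}^\tau h(X_t)\,dt\le C_*\,E\int_{\sigma_a\wedge\tau}^\tau(1-h(X_t))\,dt.$$
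Since $C_*\ge1$, adding the contributions proves the bound.

Two examples, both started at the origin, give sharpness.

*Case $b\ge a$.* Take $X_t=(t,N_t)$, where $N$ is a unit Poisson process with first jump time $\xi$. Take $K=[\log(1/b),\infty)\times\{0\}$. Then $h(0)=b$, so $\sigma_b=0$, and $\gamma=\xi1_{\{\xi>\log(1/b)\}}$. Hence
$$\frac{E|\sigma_b-\gamma|}{E|\xi-\gamma|}=\frac{\psi_\infty(b)}{1-\psi_\infty(b)}\ge C_*.$$

*Case $b<a$.* Take $X_t=(t,W_t)$ with $W$ a real Brownian motion, and $K=\{R\}\times(\mathbb Z+[0,a])$. As $s\to\infty$, $P(w+W_s\in\mathbb Z+[0,a])\to a$ uniformly in $w$. So as $R\to\infty$, we have $\sigma_b\ge R-O(1)$. Meanwhile $\gamma=R$ with probability $a+o(1)$, and $\gamma=0$ otherwise. Comparing with $\tau=0$ gives
$$\liminf_{R\to\infty}\frac{E|\sigma_b-\gamma|}{E\gamma}\ge\frac{1-a}a=C_*.\qquad∎$$

### Proof of Theorem 4

Take $p=1/2$. Let $e$ be the equilibrium measure of $K$, with total mass $c$, so that $h=Ge$ for the Brownian Green kernel $G$ [PS].

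The measure $e$ is carried by $\{h=1\}$, and $h(X_t)$ is continuous. For $0<t<1$, Hunt's formula therefore shows that the Green potential of $e$ in the open set $\{h>t\}$ is $h-t$. By symmetry of Green functions, for Borel $f\ge0$,
$$cE\int_0^{\sigma_t}f(X_u)\,du=\int f\,(h-t)^+\,dx,\qquad cE\int_0^\infty f(X_u)\,du=\int fh\,dx. \tag{11}$$
With $\mu(t)=|\{h>t\}|$, this gives
$$cE\gamma=\int h^2=\int_0^12t\,\mu(t)\,dt<\infty,\qquad cE\sigma_t=\int_t^1\mu(u)\,du.$$

We may assume $E\tau<\infty$. By Theorem 1 and Proposition 11(a),
$$J(\tau)\le J(\tau\vee\sigma_{1/2})\le J(\sigma_{1/2})+EU(X_{\sigma_{1/2}}).$$
By (11) and the strong Markov property,
$$cJ(\sigma_{1/2})=\int_{1/2}^1(2t-1)\mu(t)\,dt,$$
$$cEU(X_{\sigma_{1/2}})=c\int_\theta^{1/2}\psi_d'(t)\,E(\sigma_t-\sigma_{1/2})\,dt=\int_\theta^{1/2}\big(\psi_d(t)-\tfrac12\big)\mu(t)\,dt.$$
Put $m(t)=t^q\mu(t)$, and define
$$r(t)=\frac{(\psi_d(t)-\frac12)^+}t\quad(t<\tfrac12),\qquad r(t)=2-\frac1t\quad(t\ge\tfrac12).$$
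We have shown that
$$\frac{2J(\tau)}{E\gamma}\le\frac{\int_0^1r(t)\,m(t)\,t^{1-q}\,dt}{\int_0^1m(t)\,t^{1-q}\,dt}. \tag{12}$$

By Proposition 11(b), $m$ is a positive mixture of the indicators $1_{(0,b)}$, $0<b\le1$. So the right side of (12) is a weighted average of the numbers $A(b)$, where $A(b)$ is the mean of $r$ on $(0,b)$ with weight $t^{1-q}$.

We claim that $A(b)<A(1)$ for $b<1$. The function $r$ increases on $(1/2,1)$. It is nondecreasing on $(0,1/2)$, because there $t\psi_d'=q(\psi_d-t)\ge\psi_d-\frac12$.

On $(0,1/2)$ we have $r\le2\psi_\infty(\frac12)-1=\log2$. Also $r=0$ on $(0,\theta)$, and $\theta>0.18$ because $\psi_\infty(0.18)<1/2$. Since the weight is decreasing,
$$A(b)\le A(\tfrac12)\le(1-2\theta)\log2<0.45\qquad(b\le\tfrac12).$$

Let $\bar r$ be the weighted mean of $r$ on $(1/2,1)$. Since $r$ and $t^{2-q}$ are increasing there, $\bar r$ is at least the mean with weight $1/t$. That mean is $2-1/\log2>0.55$. Thus $A(1/2)<A(1)<\bar r$, which proves the claim for $b\le1/2$. For $b\in(1/2,1)$, the weighted mean of $r$ on $(b,1)$ is at least $\bar r>A(1)$, so again $A(b)<A(1)$.

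Consequently
$$E|\tau-\gamma|=E\gamma-2J(\tau)\ge(1-A(1))\,E\gamma.$$

For a ball, $m$ is constant, and the substitution $t=H(s)$ shows that $U=\widetilde U$. So every step is an equality for $\tau=\sigma_\theta$. In this case
$$cJ(\sigma_\theta)=cEU(X_0)=\int_\theta^1\big(\psi_d(t)-\tfrac12\big)\mu(t)\,dt,$$
which identifies $1-A(1)$ with $c_d$.

Conversely, equality forces $m$ to be constant. By the asymptotics of $h$ at infinity, $m(0+)$ is the volume of the ball with the capacity of $K$. On the other hand, $m(1-)$ is the volume of $K$ with its holes filled, a set with the same capacity. The equality case of the Poincaré–Faber–Szegő isocapacitary inequality shows that this set is a ball up to a null set. ∎

## 7. The Friedland–Hayman inequality

We first prove a two-phase growth theorem for random walks.

**Proposition 12.** *Let $S$ be a symmetric random walk in $\mathbb R^d$, with $S_0=0$ and $E|S_1|^r<\infty$ for some $r\in(0,2]$. Let $v_1,v_2\ge0$ be Borel functions with $v_1v_2=0$. Suppose that for $i=1,2$:*

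- *$v_i(x)\le C(1+|x|)^{\beta_i}$ with $0\le\beta_i<r$;*
- *$(v_i(S_n))_{n\ge1}$ is a submartingale in the filtration of $S$, and $Ev_i(S_1)>0$.*

*Then $\beta_1+\beta_2\ge r$.*

*Proof.* Put $\zeta_i=\min\{n\ge1:v_i(S_n)=0\}$ and
$$Z_i(n)=E(\zeta_i\wedge n)=\sum_{k<n}P(\zeta_i>k)\ge1.$$
Then $P(\zeta_i>n)\le Z_i(n)/n$. For $r\le2$ we have
$$\tfrac12\big(|x+y|^r+|x-y|^r\big)\le(|x|^2+|y|^2)^{r/2}\le|x|^r+|y|^r.$$
By symmetry of the steps, it follows that $E|S_{n\wedge\zeta_i}|^r\le Z_i(n)\,E|S_1|^r$. Optional stopping and Hölder's inequality give
$$0<Ev_i(S_1)\le E[v_i(S_n);\zeta_i>n]\le C'Z_i(n)^{\beta_i/r}\Big(\frac{Z_i(n)}n\Big)^{1-\beta_i/r}.$$
Hence $Z_i(n)\ge c\,n^{1-\beta_i/r}$ for some $c>0$.

Apply Lemma 8 with $A_j^+=\{v_1>0\}$ and $A_j^-=\{v_2>0\}$, and sum over the lengths $0,\dots,2n-2$. This gives $Z_1(n)Z_2(n)\le2n-1$. Letting $n\to\infty$ yields $2-(\beta_1+\beta_2)/r\le1$. ∎

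With Gaussian steps and $r=2$, this proves the classical Friedland–Hayman inequality without symmetrisation.

**Proof of Theorem 7.** We may assume that both exponents are less than $2s$. Let $S$ be the isotropic $2s$-stable process at integer times. Its steps are symmetric, have a positive density, and have moments of every order $r<2s$.

Let $\omega$ be an open set with $\beta=\beta(\omega)<2s$. It suffices to construct a function $v$ that vanishes off the cone over $\omega$, is not a.e. zero, and satisfies
$$0\le v\le C|x|^\beta,\qquad v\le Pv\quad\text{a.e.} \tag{13}$$
Indeed, Proposition 12 then gives $\beta(\omega_1)+\beta(\omega_2)\ge r$ for all $r<2s$ close to $2s$.

*A subsolution in the half-space.* Write $a=1-2s$ and $\lambda=\lambda(\omega)$. By compactness of the weighted Sobolev embedding, $\lambda$ has a minimiser $\varphi\ge0$. Its trace is nonzero, since otherwise $\beta\ge\beta(\emptyset)=2s$.

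For smooth $\chi\ge0$, test the Euler–Lagrange equation with the admissible function $\chi\min(\varphi/\varepsilon,1)$. Discard the nonnegative term $\varepsilon^{-1}\int_{\{\varphi<\varepsilon\}}y^a\chi|\nabla\varphi|^2$ and let $\varepsilon\to0$. We get
$$\int_{\mathbb S_+^d}y^a\big(\nabla\varphi\cdot\nabla\chi-\lambda\varphi\chi\big)\le0.$$

Put $V(z)=|z|^\beta\varphi(z/|z|)$ for $z=(x,y)$. It has locally finite weighted energy, since $2\beta+d-2s>0$. Polar coordinates and $\lambda=\beta(\beta+d-2s)$ give
$$\int_{y>0}y^a\,\nabla V\cdot\nabla\Phi\le0 \tag{14}$$
for every compactly supported $\Phi\ge0$ in the weighted Sobolev space. Here $\Phi$ need not vanish at $y=0$.

Thus the even reflection of $V$ is a nonnegative subsolution for the $A_2$ weight $|y|^a$. Such subsolutions are locally bounded [FKS]. By homogeneity, the trace $v=V(\cdot,0)$ satisfies the first part of (13). It is nonzero, and we choose a version that vanishes off the cone.

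*Passing to the trace.* Let $0\le\xi\in C_c^\infty(\mathbb R^d)$. Let $\Xi$ be its Caffarelli–Silvestre extension, obtained by convolution with a constant multiple of $y^{2s}|z|^{-d-2s}$. By [CS], for some $c_s>0$ and all compactly supported $\Phi$ in the weighted Sobolev space,
$$\int_{y>0}y^a\,\nabla\Xi\cdot\nabla\Phi=c_s\int\Phi(\cdot,0)\,(-\Delta)^s\xi. \tag{15}$$
The form of the kernel gives $\Xi+|z\cdot\nabla\Xi|=O(|z|^{-d})$ at infinity.

Let $\eta_R$ be a radial cutoff, equal to $1$ on $|z|\le R$ and to $0$ on $|z|\ge2R$, with $|\nabla\eta_R|\le C/R$. Use (15) with $\Phi=V\eta_R$, and subtract (14) with $\Phi=\Xi\eta_R$:
$$c_s\int v\,\eta_R\,(-\Delta)^s\xi\le\int_{y>0}y^a\,(V\nabla\Xi-\Xi\nabla V)\cdot\nabla\eta_R=O(R^{\beta-2s}).$$
The last bound holds because only radial derivatives occur, and $z\cdot\nabla V=\beta V$. Since $(-\Delta)^s\xi=O(|x|^{-d-2s})$, we may let $R\to\infty$ to obtain
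$$\int v\,(-\Delta)^s\xi\le0.$$

Every mollification $v_\varepsilon$ therefore satisfies $(-\Delta)^sv_\varepsilon\le0$. This function and its derivatives are $O(1+|x|^\beta)$ with $\beta<2s$, so Dynkin's formula gives $v_\varepsilon\le Pv_\varepsilon$. Letting $\varepsilon\to0$ proves (13).

Hence $\nu^{\rm ACF}\ge s$. The pair $(\emptyset,\mathbb S^{d-1})$ attains this value. ∎
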